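\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\T{\mathcal T}
\def\tO{\widetilde O}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\pf{\noindent{\bf Proof: }}
\def\finito{\hspace*{\fill}$\blacksquare$\medskip}

\begin{document}
\title{On the tightness of Selberg's upper bound sieve in large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1947, Selberg introduced the upper bound sieve which is responsible for the factor $2^kk!$ in the classical estimate for prime $k$-tuples. His parity example shows that this sieve is optimal in dimension one. Whether it is optimal in higher dimensions has remained open. We prove that it is asymptotically optimal as the dimension $\kappa$ grows. Namely, when sifting by the primes below a large $z$ with level $z^s$, where $1\leq s\leq\kappa/\log^2\kappa$, every upper bound sieve has main term at least $1-o(1)$ times Selberg's. By linear programming duality, there are sequences with no remainder terms which attain this bound. The main step is a lower bound on polynomials of small weighted degree subject to a positivity condition. We prove it by averaging an extrapolation formula over translates of a line.
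\end{abstract}

\section{Introduction}\label{intro}

Let $P(z)$ be the product of the primes below $z$. A {\em density of dimension $\kappa$} is a multiplicative function $g$ on the squarefree integers such that $0\leq g(p)<1$ and
\begin{equation}\label{dim}
\sum_{p<x}g(p)\log p=\kappa\log x+O(1).
\end{equation}
A probability distribution on the divisors $m$ of $P(z)$ has {\em level $D$} if $\Pr[d\mid m]=g(d)$ for each $d\mid P(z)$ with $d\leq D$. Thus the events $p\mid m$ have limited independence: a set of them must be independent whenever the product of its primes is at most $D$. The upper bound problem of sieve theory asks how large $\Pr[m=1]$ can be. In applications, $m$ is the greatest common divisor of $P(z)$ and a random term of a sequence. Under full independence, the answer would be $V(z)=\prod_{p<z}(1-g(p))$.

An {\em upper bound sieve of level $D$} is a family of real weights $\lambda_d$, for $d\mid P(z)$ and $d\leq D$, such that $\lambda_1=1$ and $\theta(m):=\sum_{d\mid m}\lambda_d\geq0$ for each $m\mid P(z)$. Its {\em main term} is $\sum_d\lambda_dg(d)$. Selberg optimized over the sieves in which $\theta$ is a square.

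\begin{theorem}[Selberg \cite{Sel47}; see \cite{AO64,HR74} and Lemma 2 in \cite{Fra11}]\label{selberg}
{\bf (Upper bound in terms of the level)}
Fix a density of dimension $\kappa$ and $s>0$. As $z\to\infty$, there is an upper bound sieve of level $z^s$ with main term $(1+o(1))V(z)/\mathfrak j_\kappa(s/2)$. Here $\mathfrak j_\kappa$ is the positive continuous function given by $\mathfrak j_\kappa(x)=e^{-\gamma\kappa}x^\kappa/\Gamma(\kappa+1)$ for $0<x\leq1$, and $x\mathfrak j_\kappa'(x)=\kappa(\mathfrak j_\kappa(x)-\mathfrak j_\kappa(x-1))$ for $x>1$.
\end{theorem}

For $s\leq2$, the factor $1/\mathfrak j_\kappa(s/2)$ equals
\[
\Omega_\kappa(s):=\left(\frac{2e^\gamma}{s}\right)^\kappa\Gamma(\kappa+1).
\]
As $\kappa\to\infty$, it is $(1+o(1))\Omega_\kappa(s)$ for all $s\leq\kappa/\log^2\kappa$. Indeed, the differential equation shows that the derivative of $x^{-\kappa}\mathfrak j_\kappa(x)/\mathfrak j_\kappa(1)$ lies between $-\kappa e^{-\kappa/x}$ and $0$. The case $s=2$ gives the familiar bound on the number of prime $k$-tuples by $2^kk!$ times the Hardy--Littlewood prediction \cite{HR74}.

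Does Selberg lose anything by insisting on squares? For $\kappa=1$ and $s=2$ he does not, as his parity example shows \cite{Sel91,HB02}. For $\kappa>1$, finding the optimal sieve is an old open problem; see \cite{Sel91,Hil96} for this extremal view of sieves. The sieves of Diamond, Halberstam, and Richert \cite{DHG08} keep Selberg's upper bound when $s$ is small. In the other direction, when $\kappa$ is an integer and $1\leq s\leq2$, a product of $\kappa$ parity examples gives the factor $(2e^\gamma/s)^\kappa$, which misses $\Omega_\kappa(s)$ by $\kappa!$.

More is known when all the primes are treated as having the same size. This model problem of Selberg was studied by Brady \cite{Bra17}. For $k$-wise independent bits, Peled, Yadin, and Yehudayoff \cite{PYY11} showed that squares are optimal up to a factor which is $O(k)$ for small $k$, and exponential in $k$ when $k$ is proportional to the variance of the sum of the bits. We know of no published lower bound for the actual sieve problem which matches $\Omega_\kappa(s)$ even up to a factor $e^{o(\kappa)}$.

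The questions about sieves and about distributions are equivalent.

\begin{lemma}\label{duality}
{\bf (Duality between sieves and distributions)}
The maximum of $\Pr[m=1]$ over the distributions of level $D$ equals the minimum main term of an upper bound sieve of level $D$.
\end{lemma}

We do not determine the optimum for any fixed $\kappa>1$. We settle the problem asymptotically in $\kappa$, including the leading constant.

\begin{theorem}\label{main}
{\bf (Tightness of Selberg's sieve)}
For each $\epsilon>0$ there is $\kappa_0$ with the following property. Let $g$ be a density of dimension $\kappa\geq\kappa_0$, let $1\leq s\leq\kappa/\log^2\kappa$, and let $z$ be large enough in terms of $g,s,\epsilon$. Then:
\begin{itemize}
\item[a)] Each upper bound sieve of level $z^s$ has main term at least $(1-\epsilon)\Omega_\kappa(s)V(z)$.
\item[b)] Some distribution of level $z^s$ has $\Pr[m=1]\geq(1-\epsilon)\Omega_\kappa(s)V(z)$.
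\end{itemize}
\end{theorem}

No restriction is placed on the shape or the size of the weights. In particular, for large $k$, no choice of weights of the same level replaces $2^kk!$ by $0.99\cdot2^kk!$.

Theorem \ref{main} comes from a statement about polynomials. Let $Q=\kappa^4$, let $\T$ be the set of positive multiples of $1/Q$ less than $\kappa/s$, and put
\[
v_t=\kappa\int_t^{\min(t+1/Q,\,\kappa/s)}\frac{dx}{x}\qquad(t\in\T).
\]

\begin{theorem}\label{poly}
{\bf (Lower bound on polynomials of small weighted degree)}
Let $1\leq s\leq\kappa/\log^2\kappa$. Let $f$ be a real polynomial in the variables $(u_t)_{t\in\T}$ such that
\begin{itemize}
\item[i)] $f(0)=1$, and each monomial $\prod u_t^{k_t}$ of $f$ satisfies $\sum tk_t\leq\kappa$;
\item[ii)] all the Taylor coefficients of $G(u)=f(u)\exp(\sum v_tu_t)$ are nonnegative.
\end{itemize}
Then $G(1,\ldots,1)\geq(1-o(1))\Omega_\kappa(s)$ as $\kappa\to\infty$, uniformly in $s$ and $f$.
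\end{theorem}

The plan of the proof is taken from Bazzi \cite{Baz17}, who showed that Tiet\"av\"ainen's covering radius bound is nearly tight for $k$-wise independent distributions. After passing to polynomials by duality, he extrapolates from a Chebyshev sequence on which the polynomial has a known sign. A single sequence loses a square root factor, which he recovers by averaging over translates of the sequence. In our setting a vertical line in the complex plane plays the part of the sequence. One line loses a factor $\sqrt{2\pi\kappa}$, and we recover all of it by averaging over translates of the line.

We also use the maximum principle in the manner of Bernstein and Walsh, the method of stationary phase, and the positivity of Fej\'er's kernel. Our phase function is modeled on the usual contour integral for Selberg's weights, as in \cite{GPY09}.

\section{Paper outline}

Section \ref{prelim} fixes the notation. Section \ref{dualproof} proves Lemma \ref{duality}, and Section \ref{quant} derives Theorem \ref{main} from Theorem \ref{poly}. Section \ref{machinery} develops the extrapolation tools. Section \ref{technique} introduces the translated lines, and Section \ref{typical} evaluates the resulting integral. Theorem \ref{poly} is proved in Section \ref{together}. Section \ref{conc} lists open questions.

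\section{Preliminaries}\label{prelim}

\subsection{Terminology}

Throughout, $\kappa$ is large and $L=\log^2\kappa$. The notation $\tO(X)$ means $O(L^CX)$ for a constant $C$. Outside Section \ref{quant}, implied constants depend only on an integer $J\geq2$, which stays fixed until the last step, and on the order of any derivative being estimated.

A {\em configuration} is a vector $n=(n_t)_{t\in\T}$ of nonnegative integers. We write $|n|=\sum n_t$ and $u^n=\prod u_t^{n_t}$. For a function $q$ of $t$, let
\[
n[q]=\sum_{t\in\T}n_tq(t)\qquad\mbox{and}\qquad v[q]=\sum_{t\in\T}v_tq(t).
\]
Given $G(u)=\sum_n\mu_nu^n$ as in Theorem \ref{poly}, we view $\mu$ as a positive measure on configurations. Thus $\mu(X)=\sum_n\mu_nX(n)$, and the goal is to bound $\|\mu\|=G(1,\ldots,1)$ from below.

We have $v[1]\leq5\kappa\log\kappa$. If $q$ and its Lipschitz constant are $\tO(1)$, then comparing each term with the corresponding integral gives
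\begin{equation}\label{quad}
v[tq]=\kappa\int_0^{\kappa/s}q(t)\,dt+\tO(\kappa^{-2}).
\end{equation}
If also $q=\tO(e^{-t/3})$, the upper limit can be replaced by $\infty$, because $\kappa/s\geq L$.

\subsection{The phase of a configuration}

For $w=\sigma+i\eta$ with $\sigma\geq3/4$, define the following functions of $t>0$:
\[
\zeta=e^{-tw},\qquad A=|\zeta|,\qquad 1-\zeta=re^{i\xi}\quad(r>0,\ |\xi|<\pi/2).
\]
They satisfy
\[
1-A\leq r\leq\min(1+A,t|w|),\qquad r\sin\xi=A\sin\eta t,\qquad|\sin\xi|\leq A.
\]
The {\em phase} of $n$ is $\Psi_n(w)=2\im S_n(w)$, where $S_n$ is the holomorphic function
\[
S_n(w)=\frac{\kappa w}{2}+v[\zeta]+n[\log(1-\zeta)].
\]
Expanding the logarithm shows that $\partial_w^k\log(1-\zeta)=O(e^{-t/2})$ for each $k\geq1$. Hence
\begin{equation}\label{derivs}
S_n^{(k)}(w)=O(|n|+\kappa)\qquad(k\geq1).
\end{equation}

\section{Proof of Lemma \ref{duality}}\label{dualproof}

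This duality is standard; see \cite{HB02}. Consider maximizing $a_1$ over the vectors $(a_m)_{m\mid P(z)}$ subject to $a_m\geq0$ and $\sum_{m:\,d\mid m}a_m=g(d)$, for $d\mid P(z)$ and $d\leq D$. The constraint $d=1$ makes $a$ a probability distribution, and the fully independent distribution is feasible. The dual program minimizes $\sum\lambda_dg(d)$ subject to $\theta\geq0$ and $\lambda_1\geq1$. Its objective is the mean of $\theta$ under the independent distribution, so it is nonnegative. Dividing by $\lambda_1$, we may assume that $\lambda_1=1$. The two optima are equal. \finito

\section{Scaling and quantization}\label{quant}

We show here that Theorem \ref{poly} implies Theorem \ref{main}. By Lemma \ref{duality}, it is enough to prove (a). Fix $\kappa,g,s$, and suppose that (a) fails for a sequence of values $z\to\infty$. All limits in this section are along this sequence. Let $h$ be the multiplicative function with $h(p)=g(p)/(1-g(p))$. The offending sieves satisfy
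\begin{equation}\label{mass}
\sum_{m\mid P(z)}\theta(m)h(m)=\frac{1}{V(z)}\sum_d\lambda_dg(d)\leq(1-\epsilon)\Omega_\kappa(s).
\end{equation}

Let $t(p)$ be $\kappa\log p/(s\log z)$ rounded down to a multiple of $1/Q$. Discard the primes with $t(p)=0$. Below, $d$ and $m$ are products of the remaining primes. By (\ref{dim}) and partial summation, $\sum_{t(p)=t}g(p)\to v_t$ for each $t\in\T$, and $g(p)\to0$ uniformly over the remaining primes. Put
\[
\Lambda(y)=\sum_d\lambda_d\prod_{p\mid d}y_p=\sum_m\theta(m)\prod_{p\mid m}y_p\prod_{p\nmid m}(1-y_p).
\]
By (\ref{mass}), $\Lambda$ is bounded on the polydisc $|y_p|\leq g(p)$, uniformly in $z$. The polynomials $f_z(u)=\Lambda((g(p)u_{t(p)})_p)$ satisfy (i), since $d\leq z^s$ implies $\sum_{p\mid d}t(p)\leq\kappa$. They form a bounded sequence in a finite dimensional space, so we may assume that they converge to some $f$ satisfying (i).

Now consider
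\[
G_z(u)=\sum_m\theta(m)h(m)\prod_{p\mid m}u_{t(p)}
=\Lambda\left(\Big(\frac{h(p)u_{t(p)}}{1+h(p)u_{t(p)}}\Big)_p\right)\prod_p\big(1+h(p)u_{t(p)}\big).
\]
For $\max|u_t|\leq1/2$, the arguments of $\Lambda$ are $g(p)(u_{t(p)}+o(1))$, uniformly. Schwarz's lemma, applied on the complex line joining this point to $(g(p)u_{t(p)})_p$, shows that the first factor is $f_z(u)+o(1)$. The second factor tends to $\exp(\sum v_tu_t)$. Therefore the coefficients of $G_z$, which are nonnegative, converge to those of $G$. This gives (ii). Fatou's lemma and (\ref{mass}) give $G(1,\ldots,1)\leq(1-\epsilon)\Omega_\kappa(s)$, which contradicts Theorem \ref{poly} once $\kappa\geq\kappa_0(\epsilon)$. \finito

\section{Approximation theory machinery}\label{machinery}

From now on, $f$, $G$, and $\mu$ are as in Theorem \ref{poly}. We start with a crude bound outside the unit polydisc. Call $n$ {\em light} if $n[\min(t,1)]\leq L\kappa$.

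\begin{lemma}\label{tail}
The configurations which are not light have total measure at most $e^{-\kappa}\|\mu\|$.
\end{lemma}
\pf On the unit polydisc, $|f|\leq e^{v[1]}\|\mu\|$. Let $u_t=e^{\min(t,1)}$. The polynomial $x\mapsto f((u_te^{-t}x^{Qt})_t)$ has degree at most $Q\kappa$ and obeys the same bound for $|x|\leq1$. The maximum principle at $x=e^{1/Q}$ gives $|f(u)|\leq e^{\kappa+v[1]}\|\mu\|$. Hence $\mu(e^{n[\min(t,1)]})=G(u)\leq e^{O(\kappa\log\kappa)}\|\mu\|$, and Markov's inequality completes the proof. \finito

The next lemma converts the degree bound into an exact statement. Each coordinate in it sweeps an arc of the unit circle back and forth, much as $\cos\eta$ sweeps $[-1,1]$ in the theory of Chebyshev polynomials.

\begin{lemma}\label{key}
{\bf (Key tool)}
Let $|u_t|=1$ and $\re a_t>-1/2$ for each $t\in\T$. For real $\eta$, put
\[
E_t(\eta)=1+a_t(1-e^{-it\eta}),\qquad u_t(\eta)=u_t\frac{E_t(\eta)}{\overline{E_t(\eta)}},\qquad C_t=\frac{u_ta_t}{1+\bar a_t},
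\]
and
\[
F(\eta)=G(u(\eta))\exp\left(i\kappa\eta+2i\,v[\im(Ce^{-it\eta})]\right).
\]
Then $F$ is an absolutely convergent sum $\sum_\lambda F_\lambda e^{i\lambda\eta}$ in which all the frequencies $\lambda$ are nonnegative.
\end{lemma}
\pf Let $x=e^{it\eta}$, $B=a/(1+a)$, and $c=u(1+a)/(1+\bar a)$. Then $|B|<1$, $C=cB$, and
\[
u_t(\eta)=\frac{c(x-B)}{x(1-\bar Bx)}=-\frac Cx+\frac{c(1-|B|^2)}{1-\bar Bx}.
\]
Since $2i\im(C/x)=C/x-\bar Cx$, the terms $C/x$ cancel in the exponent:
\begin{equation}\label{Fform}
F(\eta)=e^{i\kappa\eta}f(u(\eta))\exp\left(v\left[\frac{c(1-|B|^2)}{1-\bar Bx}-\bar Cx\right]\right).
\end{equation}
The last factor and the functions $xu_t(\eta)$ are absolutely convergent power series in the variables $x$. A monomial $\prod u_t^{k_t}$ of $f$ contributes the further factor $e^{i(\kappa-\sum tk_t)\eta}$, whose frequency is nonnegative by (i). \finito

\begin{corollary}\label{line}
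{\bf (Extrapolation from a line)}
The function $F_\sigma(\eta)=\mu(e^{i\Psi_n(\sigma+i\eta)})$ extends to a bounded holomorphic function on the upper half-plane, continuous up to the real line, and
\[
F_\sigma(i\sigma)=\rho(\sigma):=\exp\left(v[1-e^{-2\sigma t}]-\kappa\sigma\right).
\]
\end{corollary}
\pf Take $u=1$ and $a=A/(1-A)$. Then $B=C=A$, $c=1$, and $u_t(\eta)=e^{2i\xi}$, so $F=F_\sigma$. At $\eta=i\sigma$ we have $x=A$ and $u(\eta)=0$. Now use (\ref{Fform}) and $f(0)=1$. \finito

Other choices of $a$ show that $\mu$ cannot correlate with $u^n$ on certain half-spaces. A {\em cutoff} is a function $\chi(n)=\psi(n[q_1]/\kappa,\ldots,n[q_7]/\kappa)$ which vanishes when $|n|>2L^6\kappa$, where the $q_k$ are real and $O(1)$, and $\psi$ is smooth with derivatives $\tO(1)$ of each fixed order, including order zero.

\begin{lemma}\label{forbid}
{\bf (Forbidden half-spaces)}
Let $|u_t|=1$ for each $t$. Let $b>1/2$ and $\phi$ be real functions on $\T$ such that $\cos\phi\neq0$ and such that $a=be^{-i\phi}/\cos\phi-1$ satisfies $t(1+t)|a|=\tO(1)$. Put
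\[
\ell(n)=\kappa+2n[t(b-1)]-2v\left[t\left(1-\frac{\cos^2\phi}{b}\right)\right]+2v\big[t|u-e^{2i\phi}|\big].
\]
If $\chi$ is a cutoff and $\ell(n)\leq-\kappa L^{-70}$ whenever $\chi(n)\neq0$, then $\mu(\chi u^n)=\tO(\|\mu\|/\kappa)$.
\end{lemma}
\pf We have $\re a=b-1>-1/2$. With $C$ as in Lemma \ref{key}, let
\[
\delta=\kappa-2v[t\re C]\qquad\mbox{and}\qquad\ell_0(n)=\delta+2n[t\re a].
\]
Since $|a/(1+\bar a)|<1$ and $e^{2i\phi}a/(1+\bar a)=1-e^{i\phi}\cos\phi/b$, we have $\ell_0\leq\ell$. On the support of $\chi$, it follows that $\ell_0/\kappa\leq-L^{-70}$, and also $\ell_0/\kappa=\tO(1)$. Choose a smooth $\psi_0$, compactly supported in $(-\infty,0)$ and equal to $1$ at all these values of $\ell_0/\kappa$. We can arrange that its support and derivatives have size $\tO(1)$. Without changing $\chi$, we may also assume that $\psi$ is supported in a ball of radius $\tO(1)$. Write
\[
\psi_0(x)=\int\widehat\psi_0(\tau)e^{i\tau x}d\tau\qquad\mbox{and}\qquad\psi(x)=\int\widehat\psi(y)e^{iy\cdot x}dy.
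\]
The integrals of $(1+\tau^2)|\widehat\psi_0|$ and $(1+|y|)|\widehat\psi|$ are $\tO(1)$.

For each $y$, apply Lemma \ref{key} to $a$ and $ue^{iy\cdot q/\kappa}$, and call the resulting function $F^y$. As $\psi_0$ vanishes at all nonnegative numbers, $\int\widehat\psi_0(\tau)F^y(\tau/\kappa)\,d\tau=0$. Divide the exponential factor in $F^y(\tau/\kappa)$ by its value at $\tau=0$, which has modulus one. Since $v[t(1+t)|C|]=\tO(\kappa)$, the quotient is
\[
e^{i\tau\delta/\kappa}+\tO\big((\tau^2+|\tau||y|)/\kappa\big).
\]
Integrating against $\widehat\psi(y)$ now gives
\[
\int\widehat\psi_0(\tau)\,e^{i\tau\delta/\kappa}\,
\mu\left(\chi u^n\prod_t\Big(E_t(\tau/\kappa)\big/\overline{E_t(\tau/\kappa)}\Big)^{n_t}\right)d\tau=\tO(\|\mu\|/\kappa).
\]
For all real $\eta$ we have $E_t/\bar E_t=e^{2it\eta\re a_t}+\tO(\eta^2)$. This is Taylor's formula if $|ta_t\eta|\leq1/2$, and it is trivial otherwise. As $|n|=\tO(\kappa)$ on the support of $\chi$, the product there is $e^{2i\tau n[t\re a]/\kappa}+\tO(\tau^2/\kappa)$. So the left side is $\mu(\chi u^n\psi_0(\ell_0/\kappa))=\mu(\chi u^n)$, up to an error $\tO(\|\mu\|/\kappa)$. \finito

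\section{Proof technique}\label{technique}

Let $\Delta=\kappa^{-1/4}$. By (\ref{quad}) and the inequality $\int_0^x(1-e^{-t})\,dt/t\geq\log x+\gamma$,
\begin{equation}\label{rho}
\rho(\sigma)\geq(1-o(1))\left(\frac{2e^\gamma\kappa}{s}\right)^\kappa\sigma^\kappa e^{-\kappa\sigma}\qquad\mbox{for }|\sigma-1|\leq2\Delta.
\end{equation}

\paragraph{What one line gives.}
Corollary \ref{line} and the maximum principle give $\|\mu\|\geq\rho(1)$. This is the desired bound with $(\kappa/e)^\kappa$ in place of $\Gamma(\kappa+1)$, so it loses a factor of about $\sqrt{2\pi\kappa}$. Translating the line brings back the Gamma function. The measure $\sigma^\kappa e^{-\kappa\sigma}d\sigma$ is concentrated within $O(\kappa^{-1/2})$ of $1$, so
\begin{equation}\label{gamma}
\int_{1-\Delta}^{1+\Delta}\rho(\sigma)\,d\sigma\geq(1-o(1))\frac{\Omega_\kappa(s)}{\kappa}.
\end{equation}

We will express $\rho(\sigma)$ by Cauchy's formula with the kernel
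\[
K(w)=-\frac{H(w)W(\eta)}{\pi\kappa}\cdot\frac{\eta+i\sigma}{\eta-i\sigma},
\]
where
\[
H(w)=v\left[t^2\,\frac{e^{-2\sigma t}-e^{-2t(\sigma-i\eta)}}{1-e^{-t(\sigma-i\eta)}}\right],
\qquad
W(\eta)=\left(\frac{\eta}{(\eta+i/L)(1-i\eta/L)}\right)^{\lceil\log\kappa\rceil}.
\]
For fixed $\sigma$, both $H$ and $W$ are holomorphic in $\im\eta\geq0$, with $H=O(\kappa)$ and $|W|\leq1$. For real $\eta$, the derivatives of $K$ in $\sigma$ and $\eta$ are $\tO(1)$, and
\begin{equation}\label{Kbound}
\pi|K(w)|\leq|H(w)|/\kappa.
\end{equation}

Fix a smooth $\vartheta:\mathbb R\to[0,1]$ which equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. Fix a smooth $\omega\geq0$, supported in $[-1,1]$, whose integer translates sum to $1$. For each integer $\nu$ with $L^{-2}\leq\nu\Delta\leq L^2$, put
\[
w_\nu=1+i\nu\Delta\qquad\mbox{and}\qquad\omega_\nu(w)=\vartheta\big((\sigma-1)/\Delta\big)\,\omega(\eta/\Delta-\nu).
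\]
There are $\tO(\kappa^{1/4})$ such integers. Double integrals below are with respect to $d\sigma\,d\eta$.

\begin{lemma}\label{translated}
{\bf (Translated lines approach)}
\[
(1-o(1))\frac{\Omega_\kappa(s)}{\kappa}\leq2\re\sum_\nu\iint\mu(e^{i\Psi_n})K\omega_\nu+O(\kappa^{-2}\|\mu\|).
\]
\end{lemma}
\pf For fixed $\sigma$, the function $F_\sigma K$ decays like $|\eta|^{-\lceil\log\kappa\rceil}$ in the upper half-plane, and its only pole there is $\eta=i\sigma$. At that point $H=v[t^2e^{-2\sigma t}]=(1+o(1))\kappa/4$ and $W=1-o(1)$. By Corollary \ref{line} and the residue theorem,
\[
\int_{\mathbb R}F_\sigma K\,d\eta=\frac{4\sigma}{\kappa}\cdot(1+o(1))\frac\kappa4\cdot\rho(\sigma)=(1+o(1))\rho(\sigma).
\]
Replacing $\eta$ by $-\eta$ conjugates the integrand. Because of $W$, the integral of $|K|$ over the ranges $|\eta|\leq2L^{-2}$ and $|\eta|\geq L^2/2$ is $O(\kappa^{-2})$. Multiply by $\vartheta((\sigma-1)/\Delta)$, integrate over $\sigma$, and use (\ref{gamma}). \finito

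\subsection{Discussion and proof outline}

For a fixed configuration $n$, the integral over the plane is governed by the zeros $w_*$ of $S_n'$. Each contributes an amplitude $\pi|K(w_*)|/|S_n''(w_*)|$. Lemma \ref{forbid} will let us discard all $n$ except those which resemble the vector $r^2v$ at a point of the line $\sigma=1$. Such an $n$ contributes a single zero, at which $|S_n''|$ is close to $|H|$. By (\ref{Kbound}), its amplitude is then at most about $1/\kappa$.

This proves Theorem \ref{poly} up to a factor of $2$. To remove that factor, we show that $\mu$ does not correlate with the higher harmonics $e^{ij\Psi_n}$, and we use the positivity of $\mu$. This step needs the following inequality, proved in Section \ref{harmproof}.

\begin{lemma}\label{harm}
Let $w=1+i\eta$ with $\eta>0$. For each integer $j\geq2$,
\[
\int_0^\infty r\,(\sin^2j\xi-2+2\cos\xi)\,dt\geq\frac{\eta^2}{200(1+\eta^2)}.
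\]
\end{lemma}

\section{Typical configurations}\label{typical}

Fix $\nu$. In this section, $\zeta,A,r,\xi$ are evaluated at $w_\nu$. Consider the five real functions
\[
q_1=\im\frac{t\zeta}{1-\zeta},\qquad q_2+iq_3=\frac{t^2\zeta}{(1-\zeta)^2},\qquad q_4=te^{-t},\qquad q_5=t\left(\frac1r-1\right).
\]
Each is $O(e^{-t/2})$. Let $Y_k(n)=n[q_k]-v[r^2q_k]$, and define the cutoffs
\[
\chi^0=\vartheta\left(\frac{|n|}{\kappa L^6}\right)\vartheta\left(\frac{\re S_n'(w_\nu)}{\kappa L^{-66}}\right),\qquad
\chi^k=\chi^{k-1}\,\vartheta\left(\frac{Y_k}{\kappa L^{-30}}\right)\quad(1\leq k\leq5).
\]
Put $\chi_\nu=\chi^5$.

\begin{lemma}\label{local}
{\bf (Localization)}
\begin{itemize}
\item[a)] $\iint\mu\big((1-\chi_\nu)e^{i\Psi_n}\big)K\omega_\nu=\tO(\kappa^{-3/2}\|\mu\|)$.
\item[b)] $\iint\mu\big(\chi_\nu e^{ij\Psi_n}\big)\omega_\nu=\tO(\kappa^{-3/2}\|\mu\|)$ for $2\leq j\leq J$.
\end{itemize}
\end{lemma}
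\pf Let $b_0=\re\frac1{1-\zeta}=\frac{\cos\xi}{r}$. Since $r\leq\min(2,t|w_\nu|)$, there is an absolute $c>0$ such that
\begin{equation}\label{b0}
t\left(b_0-\frac12\right)=\frac{t(1-A^2)}{2r^2}\geq cL^{-4}\qquad\mbox{for all }t>0.
\end{equation}
For $w$ in the support of $\omega_\nu$ and $1\leq j\leq J$, the function $e^{ij\Psi_n(w)}$ is $u^n$ times a unimodular number independent of $n$, where $|u_t|=1$ and
\begin{equation}\label{uclose}
v\big[t|u-e^{2ij\xi}|\big]=O(\kappa\Delta).
\end{equation}
This support has area $O(\kappa^{-1/2})$, so the bound in Lemma \ref{forbid} suffices whenever that lemma applies.

{\em Proof of (a), first part: $1-\chi^0$.}
By Lemma \ref{tail}, we may assume that $n$ is light. Let $Z=|\re S_n'(w_\nu)|$. We have $t(b_0-1)\geq cL^{-4}-2\min(t,1)$. For $t\leq1$ this follows from (\ref{b0}), and for $t>1$ from $t|b_0-1|\leq t/(e^t-1)\leq1$. Since $\re S_n'(w_\nu)=n[t(b_0-1)]+O(\kappa)$, we get
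\[
|n|=O(L^4Z+L^5\kappa).
\]
If $Z\leq\kappa L^{-66}$, this forces $\chi^0(n)=1$. Otherwise, (\ref{derivs}) shows that all the derivatives of $S_n$ are $\tO(Z)$. Then $|\partial_\eta\Psi_n|=2|\re S_n'|\geq Z$ on the support of $\omega_\nu$. Two integrations by parts in $\eta$ give
\[
\iint e^{i\Psi_n}K\omega_\nu=\tO\big(\Delta^2(Z\Delta)^{-2}\big)=\tO(\kappa^{-2}).
\]

{\em Proof of (a), second part: $\chi^{k-1}-\chi^k$.}
This function is a sum of two cutoffs, one for each sign of $Y_k$. On their supports, $|Y_k|\geq\kappa L^{-30}$ and $Z\leq2\kappa L^{-66}$. Take one of them, and let $\delta=\pm L^{-35}$ have the sign opposite to that of $Y_k$. We use Lemma \ref{forbid} with
\[
\phi=\xi\qquad\mbox{and}\qquad b=b_0+\delta q_k/t.
\]
By (\ref{b0}), $b>1/2$, and $a=(\zeta+\delta q_k/(tb_0))/(1-\zeta)$ satisfies $t(1+t)|a|=O(1)$. As $\cos\xi=b_0r$,
\[
\frac{\cos^2\xi}{b}=1-\re\zeta-\frac{\delta q_kr^2}{t}+\frac{\delta^2q_k^2r^2}{t^2b}.
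\]
Using (\ref{uclose}) and $r^2/t^2=O(L^4)$, we obtain
\[
\ell(n)=2\re S_n'(w_\nu)+2\delta Y_k+O(\kappa\delta^2L^4+\kappa\Delta)\leq-2\kappa L^{-65}+O(\kappa L^{-66}).
\]
So Lemma \ref{forbid} applies. Summing over $k$ and adding the first part proves (a).

{\em Proof of (b).}
Take $b=1/r>1/2$. Where $|j\xi|\leq1$, let $\phi=j\xi$; there $a=O(A/r)$. The remaining values of $t$ are $O(1)$, because $|\sin\xi|\leq A$. For those, choose $\phi$ with $|\phi-j\xi|\leq L^{-6}$ and $|\cos\phi|\geq L^{-7}$. In both cases $t(1+t)|a|=\tO(1)$. By (\ref{uclose}),
\[
\ell(n)=\kappa+2Y_5+2v\big[t(r-r^2-1+r\cos^2j\xi)\big]+O(\kappa L^{-6}).
\]
Now $1+r^2=A^2+2r\cos\xi$ and $2v[tA^2]=\kappa+o(1)$. So, on the support of $\chi_\nu$,
\[
\ell(n)=-2v\big[tr(\sin^2j\xi-2+2\cos\xi)\big]+O(\kappa L^{-6}).
\]
The function $r(\sin^2j\xi-2+2\cos\xi)$ is $O(A^2)$ and has Lipschitz constant $O(|w_\nu|)$. By (\ref{quad}) and Lemma \ref{harm}, $\ell(n)\leq-\kappa L^{-4}/200$, and Lemma \ref{forbid} applies again. \finito

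\begin{lemma}\label{saddle}
{\bf (Stationary phase)}
Suppose that $\chi_\nu(n)\neq0$ for some $\nu$. There is a point $w_*=w_*(n)$ such that, for every $\nu$ with $\chi_\nu(n)\neq0$:
\begin{itemize}
\item[a)] $|S_n''(w_*)|=(1+o(1))|H(w_\nu)|$, and $|H(w_\nu)|\geq c\kappa L^{-4}$ for an absolute $c>0$.
\item[b)] If $X$ is $\omega_\nu$ or $K\omega_\nu$, and $1\leq j\leq J$, then
\[
\iint e^{ij\Psi_n}X=\frac{\pi X(w_*)}{j|S_n''(w_*)|}\,e^{ij\Psi_n(w_*)}+\tO(\kappa^{-3/2}).
\]
\end{itemize}
\end{lemma}
\pf Let $\eta=\nu\Delta$. We have
\[
\frac{A^2-\bar\zeta^2}{1-\bar\zeta}=-2i(e^{i\xi}-r)\sin\xi,
\]
whose real part is $2\sin^2\xi\geq\frac12A^2\sin^2\eta t$. By (\ref{quad}),
\[
\re H(w_\nu)\geq\frac\kappa2\int_0^\infty te^{-2t}\sin^2\eta t\,dt-o(1)\geq c\kappa L^{-4}.
\]
Differentiating $S_n$ and using $r^2=(1-\zeta)(1-\bar\zeta)$ gives the identities
\[
\im S_n'(w_\nu)=Y_1\qquad\mbox{and}\qquad S_n''(w_\nu)=\overline{H(w_\nu)}-Y_2-iY_3.
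\]
Thus $S_n'(w_\nu)=O(\kappa L^{-30})$. By (\ref{derivs}), $S_n'''=O(\kappa L^6)$, so $S_n''=(1+O(L^{-2}))\overline{H(w_\nu)}$ on the disc $|w-w_\nu|\leq L^{-12}$. By Rouch\'e's theorem, $S_n'$ has exactly one zero $w_*$ in this disc, and $|w_*-w_\nu|=O(L^{-26})$.

To see that $w_*$ does not depend on $\nu$, note that
\[
\frac{n[q_4]}{\kappa}=\frac{v[r^2q_4]}{\kappa}+O(L^{-30})=\frac43-\frac{4}{4+\eta^2}+O(L^{-30}).
\]
The left side does not involve $\nu$. On $[L^{-2},L^2]$, the derivative of $-4/(4+\eta^2)$ is at least $L^{-6}$. Hence all the relevant points $w_\nu$ lie within $O(L^{-24})$ of each other, and they give the same zero. This proves (a).

For (b), write $S_n(w)-S_n(w_*)=y(w)^2$ on the disc $|w-w_*|\leq L^{-12}/2$, where
\[
y(w)=\sqrt{S_n''(w_*)/2}\;(w-w_*)(1+e(w)),
\]
and $e$ is holomorphic, $O(L^{-2})$, and zero at $w_*$. By Cauchy's estimates, $y$ is a conformal coordinate on $|w-w_*|\leq L^{-13}$, which contains the support of $X$. Put $\widetilde X(y)=X(w(y))|w'(y)|^2$ and $R=\Delta|S_n''(w_*)|^{1/2}$. Then $\widetilde X$ is supported in a disc of radius $O(R)$, and its derivatives of order $k$ are $\tO(\kappa^{-1}R^{-k})$. With $y=y_1+iy_2$, we have $\Psi_n=\Psi_n(w_*)+4y_1y_2$. If $\widetilde X(y)=\int\widehat X(x)e^{ix\cdot y}dx$, Fourier inversion gives
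\[
\int e^{4ijy_1y_2}\widetilde X(y)\,dy_1dy_2=\frac{\pi}{2j}\int\widehat X(x)e^{-ix_1x_2/(4j)}dx=\frac{\pi}{2j}\widetilde X(0)+\tO(\kappa^{-1}R^{-2}).
\]
Finally, $\widetilde X(0)=2X(w_*)/|S_n''(w_*)|$ and $R^{-2}=\tO(\kappa^{-1/2})$. \finito

\section{Putting things together}\label{together}

For each pair $(n,\nu)$ with $\chi_\nu(n)\neq0$, place the nonnegative mass
\[
\mu_n\,\chi_\nu(n)\,\omega_\nu(w_*)\,\frac{\pi|K(w_\nu)|}{|S_n''(w_*)|}
\qquad\mbox{at the point}\qquad
\frac{K(w_\nu)}{|K(w_\nu)|}\,e^{i\Psi_n(w_*)}
\]
of the unit circle. Here $K(w_\nu)\neq0$ by Lemma \ref{saddle}(a). Let $c_j$ be the $j$th moment of the resulting measure.

By (\ref{Kbound}), Lemma \ref{saddle}(a), and $\sum_\nu\omega_\nu\leq1$,
\begin{equation}\label{c0}
c_0\leq(1+o(1))\|\mu\|/\kappa.
\end{equation}
Next, combine Lemmas \ref{translated}, \ref{local}(a), and \ref{saddle}(b). There are $\tO(\kappa^{1/4})$ values of $\nu$, and $K(w_*)=K(w_\nu)+\tO(\Delta)$ whenever $\omega_\nu(w_*)\neq0$. Therefore
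\begin{equation}\label{c1}
(1-o(1))\Omega_\kappa(s)/\kappa\leq2\re c_1+\tO(\kappa^{-5/4}\|\mu\|).
\end{equation}
For $2\leq j\leq J$, combine Lemmas \ref{local}(b) and \ref{saddle}(b), multiply by $jK(w_\nu)^j/|K(w_\nu)|^{j-1}=O(1)$, and sum over $\nu$. This gives
\begin{equation}\label{cj}
c_j=\tO(\kappa^{-5/4}\|\mu\|).
\end{equation}

Fej\'er's kernel, translated by $\pi$, is nonnegative. Integrating it against our measure,
\[
c_0+2\sum_{j=1}^J(-1)^j\left(1-\frac{j}{J+1}\right)\re c_j\geq0.
\]
By (\ref{cj}), it follows that $2\re c_1\leq(1+1/J)c_0+o(\|\mu\|/\kappa)$. With (\ref{c0}) and (\ref{c1}), we conclude that
\[
(1-o(1))\,\Omega_\kappa(s)\leq\left(1+\frac1J+o(1)\right)\|\mu\|.
\]
As $J$ is arbitrary, Theorem \ref{poly} follows. \finito

\subsection{Proof of Lemma \ref{harm}}\label{harmproof}

Let $\beta=\arctan\eta$, $c=\cos\beta$, and $\alpha=\eta t$. Put
\[
I=2\int_0^\infty r(1-\cos\xi)\,dt\qquad\mbox{and}\qquad I_j=\int_0^\infty r\sin^2j\xi\,dt.
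\]
We must show that $I_j-I\geq\frac1{200}\sin^2\beta$. This follows from three estimates:
\begin{itemize}
\item[a)] $I\leq0.455\sin^2\beta$ and $I\leq0.35$.
\item[b)] If $c\geq0.3$, then $I_j\geq\frac6{13}\sin^2\beta$.
\item[c)] If $c<0.3$, then $I_j\geq0.36$.
\end{itemize}

\paragraph{Proof of (a).}
Write $h(x)=1-\sqrt{1-x}=\sum_{k\geq1}d_kx^k$, so that $d_k>0$ and $d_1=1/2$. Integrating $h$, $h/x$, and $h^2/x$ over $[0,1]$ gives
\[
\sum_k\frac{d_k}{k+1}=\frac13,\qquad\sum_k\frac{d_k}{k}=2-2\log2,\qquad\sum_{k,l}\frac{d_kd_l}{k+l}=3-4\log2.
\]
We have $r(1-\cos\xi)=2(\im h(\zeta))^2=|h(\zeta)|^2-\re h(\zeta)^2$. Hence, with $\delta=|k-l|/(k+l)$,
\[
I=2\sum_{k,l}\frac{d_kd_l}{k+l}\left(\frac{1}{1+\delta^2\eta^2}-\frac{1}{1+\eta^2}\right).
\]
The bracket is at most $\sin^2\beta$, and $6-8\log2<0.455$. This proves the first bound. Since $(1+\delta^2\eta^2)(1+\eta^2)\geq(1+\delta)^2\eta^2$, the bracket is also at most $\frac{1-\delta}{1+\delta}=\frac{\min(k,l)}{\max(k,l)}$. Use this when $k=1$ or $l=1$, and the bound $1$ otherwise:
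\[
I\leq6-8\log2-2\sum_kd_k\left(\frac{2}{k+1}-\frac1k\right)=\frac{26}{3}-12\log2<0.35.
\]

\paragraph{Proof of (b).}
Let $E(y)=\eta\cos y-\sin y=\sin(\beta-y)/c$. Differentiating $\log(1-\zeta)$ in $t$ gives $\xi'=E(\xi)/r-\eta$. Therefore
\[
r+\frac{4E(\xi)\xi'}{\eta^2}=\frac1r\left(r-\frac{2E(\xi)}{\eta}\right)^2\geq0.
\]
Multiply by $\sin^2j\xi$ and integrate. As $\xi$ tends to $\beta$ at $0$ and to $0$ at infinity,
\[
I_j\geq\frac{4c}{\sin^2\beta}\int_0^\beta\sin(\beta-y)\sin^2jy\,dy
=\frac{2c}{1+c}\cdot\frac{4j^2-2\sin^2(j\beta)/(1-c)}{4j^2-1}.
\]
The inequality $|\sin j\beta|\leq jc\sin\beta$ holds for $j=2$. It holds for $j=3$ because $|4c^2-1|\leq3c$ when $1/4\leq c\leq1$. By subadditivity of $|\sin|$, it holds for all $j\geq2$. So the last fraction is at least $1-c^2$, while $2c/(1+c)\geq6/13$.

\paragraph{Proof of (c).}
Here $\eta^2>10$. Let $U=\sin j\xi/\sin\xi$. Then
\[
r\sin^2j\xi=\frac{U^2A^2\sin^2\alpha}{r}\qquad\mbox{and}\qquad\frac1r\geq\frac{3-r^2}{2}=1+A\cos\alpha-\frac{A^2}{2}.
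\]
Thus, for any function $Z$ of $t$ with $0\leq Z\leq U^2A^2$,
\begin{equation}\label{window}
I_j\geq\int_0^\infty Z\left(\frac{2-A^2}{4}(1-\cos2\alpha)+\frac A4(\cos\alpha-\cos3\alpha)\right)dt.
\end{equation}

Suppose first that $j=2$. Since $|\sin\xi|\leq A$, we can take $Z=4A^2(1-A^2)$. With $x=4\eta^2>40$, the right side of (\ref{window}) is
\[
\frac5{12}+\left(\frac{12}{16+x}-\frac{4}{4+x}-\frac{6}{36+x}\right)+e(\eta^2)-e(9\eta^2),
\qquad e(y)=\frac{30-2y}{(9+y)(25+y)}.
\]
The bracket is positive, as one sees on multiplying it by $16+x$. Also $e(9\eta^2)<0$, and $e(y)\geq-1/32$ because $(9+y)(25+y)\geq64y$. Hence $I_2\geq\frac5{12}-\frac1{32}>0.36$.

Now let $j\geq3$ and $a^2=6/(j^2-1)\leq3/4$. With $s_k=\sin^{-2}(k\pi/j)$, we have the classical identities
\[
U^2=j^2\prod_{k=1}^{j-1}(1-s_k\sin^2\xi)\qquad\mbox{and}\qquad\sum_{k=1}^{j-1}s_k=\frac{j^2-1}{3}=\frac{2}{a^2}.
\]
The largest $s_k$ occurs twice, so $a^2s_k\leq1$ for all $k$. Put $y=A/a$. When $y\leq1$, Bernoulli's inequality gives $1-s_k\sin^2\xi\geq1-a^2s_ky^2\geq(1-y^2)^{a^2s_k}$, and hence $U^2\geq j^2(1-y^2)^2$. So we can take $Z=(6+a^2)y^2(1-y^2)^2$ for $y\leq1$, and $Z=0$ otherwise. Let
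\[
R_m(x)=\left|\int_{y\leq1}6y^m(1-y^2)^2e^{ixt}dt\right|=\frac{48}{\sqrt{(m^2+x^2)((m+2)^2+x^2)((m+4)^2+x^2)}}.
\]
Then $R_2(0)=1$ and $R_4(0)=1/4$. Since $\eta^2>10$,
\[
R_2(2\eta)<0.111,\qquad R_3(\eta)<0.243,\qquad R_3(3\eta)<0.039,\qquad R_4(2\eta)<0.073.
\]
By (\ref{window}),
\begin{align*}
I_j&\geq\left(1+\frac{a^2}{6}\right)\left(\frac{1-R_2(2\eta)}{2}-\frac a4\big(R_3(\eta)+R_3(3\eta)\big)-\frac{a^2}{4}\Big(\frac14+R_4(2\eta)\Big)\right)\\
&\geq\left(1+\frac{a^2}{6}\right)\left(0.444-0.071a-0.081a^2\right).
\end{align*}
All the nonconstant coefficients of the last polynomial are negative, and its value at $a=\sqrt3/2$ exceeds $0.361$. \finito

\section{Conclusion}\label{conc}

Three questions are left open.

\begin{itemize}
\item Is Selberg's bound at $s=2$ exactly optimal for a fixed $\kappa>1$? The case $\kappa=2$ concerns the constant $8$ in his bound for twin primes. Our stationary phase estimates give no information about it.

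\item What is the optimal constant when $s$ is proportional to $\kappa$? In that range the integral in Lemma \ref{harm} stops at $t=\kappa/s$, and our proof does not determine its sign. If a higher harmonic is not forbidden, squares may cease to be asymptotically optimal.

\item The distributions in Theorem \ref{main} come from duality. Is there an arithmetic construction of them, comparable to the one which the Liouville function provides in dimension one?
\end{itemize}

\end{document}
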